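\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fU}{\mathfrak U}
\DeclareMathOperator{\dv}{div}
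\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{Implosion at infinite time for the Landau--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the spatially inhomogeneous Landau equation with Coulomb potential in $\R^3$, we construct global smooth solutions with Schwartz initial data whose mass density decays like $t^{-3/r}$, with $r$ close to $3-\sqrt3$, instead of at the dispersive rate $t^{-3}$. Their velocity distribution $\int f\dd x$ blows up as $t\to\infty$. In self-similar variables they converge to the local Maxwellian of an imploding solution of the compressible Euler equations. The data can be taken arbitrarily small in any polynomially weighted $L^\infty$ space.
\end{abstract}

\maketitle

\section{Introduction}

The Landau equation is the form that the Boltzmann equation takes for particles interacting through the Coulomb force. For a particle density $f(t,x,v)\ge0$, with $x,v\in\R^3$, it is
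\begin{equation}\label{e:Landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad
Q(f,g)=\dv_v\big(A[f]\nabla_vg-b[f]g\big)=A[f]:D_v^2g+8\pi fg,
\end{equation}
where
\[
A[f]=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big)*_vf,\qquad b[f]=\dv_vA[f]=-\frac{2v}{|v|^3}*_vf .
\]

The large-data regularity theory of \eqref{e:Landau} and of the non-cutoff Boltzmann equation is conditional, usually on bounds for hydrodynamic quantities such as $\rho_f=\int f\dd v$. Henderson, Snelson and Tarfulea \cite{HSTlandau,HST} showed that the lower bounds among these conditions are generated by the equation itself. This leaves the upper bounds, that is, the question of whether a physical collision operator can concentrate a gas. For a finite mass of gas in the whole space, the natural upper bound is the dispersive estimate
\begin{equation}\label{e:dispersive}
\sup_x\rho_f(t,x)\le C_f\,t^{-3}.
\end{equation}
It holds for every Schwartz solution of the free transport equation. In the variables that compactify time (Section \ref{s:conformal}), it says exactly that the mass density stays bounded.

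We prove that \eqref{e:dispersive} is false for \eqref{e:Landau}. The cause is a hydrodynamic implosion. Implosions along which $f$ stays bounded cannot occur in finite time for the Coulomb potential \cite{GH}. We show that they do occur at $t=\infty$.

We use the following theorem of Shao, Wang, Wei and Zhang \cite{SWWZ}, stated in our normalization. (Its proof checks the sign of one constant by computer.) For each $r$ in a sequence in $(1,3-\sqrt3)$ that converges to $3-\sqrt3$, set
\[
\beta=1/r,\qquad a=1-\beta .
\]
Then there are a smooth radial function $\fn>0$ and a smooth radial vector field $\fu$ on $\R^3$ that solve the self-similar Euler equations of a monatomic gas,
\begin{equation}\label{e:profile}
a\fn+(\beta y+\fu)\cdot\nabla\fn+\tfrac13\fn\dv\fu=0,\qquad
a\fu+(\beta y+\fu)\cdot\nabla\fu+\tfrac13\fn\nabla\fn=0,
\end{equation}
and that satisfy, for all $q\ge0$ and some $\kappa\in(0,\beta)$,
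\begin{equation}\label{e:repulsive}
\fn\gtrsim\jp y^{1-r},\qquad|\nabla^q\fn|+|\nabla^q\fu|\lesssim\jp y^{1-r-q},\qquad
\fb:=\tfrac13|\nabla\fn|-\lambda_{\min}(\nabla\fu)\le\beta-\kappa .
\end{equation}
We call $(r,\fn,\fu)$ a \emph{profile}, and write $\fc=\fn/\sqrt{15}$ and $\mu(\xi)=(2\pi)^{-3/2}e^{-|\xi|^2/2}$.

\begin{theorem}\label{t:main}
For every profile there are $t_0>0$ and a bounded solution $0\le f\in C^1([t_0,\infty);\mathcal S(\R^6))$ of \eqref{e:Landau} with the following properties.
\begin{enumerate}
\item[(a)] The mass density satisfies $\rho_f\lesssim t^{-3}$ for $|x|\ge t$, and
\[
\rho_f(t,x)\approx t^{-3}\big(t^{-1/r}+|x|/t\big)^{-3(r-1)}\qquad\text{for }|x|\le t .
\]
In particular, $\sup_x\rho_f(t,x)\approx t^{-3/r}$.
\item[(b)] Locally uniformly in $(y,w)\in\R^6$,
\[
\lim_{t\to\infty}f\big(t,\,t^{a}y,\,t^{-\beta}(y+w)\big)=\mu\Big(\frac{w-\fu(y)}{\fc(y)}\Big).
\]
\item[(c)] The velocity distribution blows up: $\int f(t,x,0)\dd x\gtrsim t^{3-3/r}$ for large $t$. Moreover, $f(t,x+tv,v)$ converges in $L^1(\R^6)$ to a function $f_\infty$ that is Gaussian in $x$ for each $v\ne0$, and
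\[
\int f_\infty(x,v)\dd x\approx|v|^{-3(r-1)}\qquad\text{for }0<|v|\le1 .
\]
\end{enumerate}
\end{theorem}

The exponent $3/r$ can be taken as close as we like to $(3+\sqrt3)/2=2.366\ldots$. Part (c) has no counterpart for spatially homogeneous solutions, which are globally smooth and relax to a Maxwellian \cite{GS,CDH}. Also, some dispersion always survives. Since $\iint|x-tv|^2f$ is conserved, every bounded Schwartz solution satisfies $\|\rho_f\|_{L^p}\lesssim t^{-3+3/p}$ for $p\le5/3$. For the solution above, this estimate holds if and only if $p<1/(r-1)$.

By a scaling that is special to the Coulomb potential, the phenomenon persists near vacuum.

\begin{corollary}\label{c:small}
Fix a profile, $\eps>0$, an integer $q$, and $0\le s<5/2$. There is a positive $f_{\rm in}\in\mathcal S(\R^6)$ with
\[
\|f_{\rm in}\|_{H^s(\R^6)}+\sum_{m\le q}\big\|\jp x^q\jp v^q\nabla_x^mf_{\rm in}\big\|_{L^\infty}\le\eps
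\]
whose solution is global and smooth, and satisfies $\sup_x\rho_f\approx t^{-3/r}$ and $\int f(t,x,0)\dd x\to\infty$ as $t\to\infty$.
\end{corollary}

Thus no theorem of Illner--Shinbrot type \cite{IS84}, which derives free decay from weighted $L^\infty$ smallness, can hold for \eqref{e:Landau}. We do not decide whether \eqref{e:Landau} can blow up in finite time. Our data are selected by adjusting finitely many parameters, and we do not claim that they are generic.

\subsection{Prior work on singularities and dispersion}
Conditional regularity for the non-cutoff Boltzmann equation is due to Imbert and Silvestre \cite{IS}, and their hypotheses were reduced to upper bounds on mass and energy in \cite{HST}. Continuation criteria for \eqref{e:Landau} are in \cite{HSTlandau,HSTrough,SS}.

Smooth Euler implosions were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG,CGSS,SWWZ}. The work closest to ours is that of Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY}. They lifted the profiles of \cite{SWWZ} to finite-time singularities of the Landau equation with kernel $|v|^{\gamma+2}$, for $\gamma\in(\sqrt3,2]$. Analogues for the Boltzmann equation with very hard potentials are in \cite{JSWZZ,NC}. These exponents lie outside the physical range $-3\le\gamma\le1$, in which $\gamma=-3$ is the Coulomb case. For soft potentials, Golding--Henderson \cite{GH} and Golding--Henderson--Silvestre \cite{GHS} found obstructions to finite-time hydrodynamic blow-up. There are homoenergetic solutions with singular hydrodynamic fields \cite{CGN}, but they have infinite mass. To our knowledge, Theorem \ref{t:main} is the first lifting of a smooth Euler implosion to \eqref{e:Landau}.

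Dispersive decay near vacuum was proved by Luk \cite{Luk} for $\gamma\in(-2,0)$ and by Chaturvedi \cite{Ch} for hard potentials. For very soft potentials, Chaturvedi and Luk \cite{CL} proved linear stability of traveling Maxwellians. Li \cite{Li} treated $\gamma\in[-3,-2]$ for a class of small data that are analytic in $v$. He showed that the gas thermalizes along each ray, and that its rescaled hydrodynamic fields follow an Euler system for a finite effective time and converge uniformly. In Theorem \ref{t:main}, this Euler flow becomes singular exactly at the end of its time interval.

\subsection{Method of proof}
The change of variables $\tau=1/t$, $X=x/t$, $V=tv-x$ preserves free transport and multiplies $Q$ by $\tau^{-2}$. It goes back to Nikol'skii in kinetic theory, and is a symmetry of monatomic gas dynamics \cite{Serre,DM}. In these variables a bounded solution undergoes about $\tau^{-1}$ collisions per dynamical time $\tau$, so an implosion at $\tau=0$ is asymptotically hydrodynamic. As in \cite{MRRS,CGSS,BCGJVY}, we use \eqref{e:repulsive} to damp high derivatives, and Brouwer's theorem to remove finitely many unstable modes. We split the solution into a local Maxwellian $M$ and a remainder, as in \cite{LYY}.

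The new difficulties are at large velocities and in the vacuum at infinity. The weight $1/M$ produces a loss that is cubic in velocity, which Coulomb collisions are too weak to absorb. Norms adapted to weaker weights \cite{CM} are nonlocal in velocity and lose a derivative against transport; this is the reason for the analytic setting of \cite{Li}. We instead use the reciprocal of a sum, $M/W+\Lambda^{-K}$, where $W$ is a spatial weight and $\Lambda^{-K}$ is an explicit barrier that does not depend on the solution. The barrier is so small that it does not disturb the coercivity of the linearized operator. Where it dominates, it is a supersolution up to an integrable error, and it enters through the general relative entropy identity \cite{MMP}. This replaces the splitting of the solution used by Caflisch \cite{Caf} with a single local energy.

\subsection{Comparison with the Boltzmann equation}
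For a Boltzmann or Landau kernel with exponent $\gamma$, the same change of variables multiplies $Q$ by $\tau^{1+\gamma}$. The number of collisions per dynamical time is then $\tau^{2+\gamma-a(3+\gamma)}$, which diverges when $\gamma<r-3$. This suggests implosion at infinite time for all $\gamma<-\sqrt3$, the mirror image of the range $\gamma>\sqrt3$ for finite time. We prove it only for \eqref{e:Landau}. Lemmas \ref{l:weights} and \ref{l:collision} use that $Q(f,\cdot)$ is a differential operator.

\subsection{Notation}
The profile is fixed; note that $\beta>3/4$. We choose, in this order, constants $k_0$ and $L$, then $k$, then $\eta$ and $\vartheta$, then $K$, and finally a small initial time $\tau_0=1/t_0$. Constants called $C_0$ depend only on the profile, and those called $C_1$ only on the profile and $L$. The constants in $C$, $O(\cdot)$, $\lesssim$ and $\approx$ may depend on everything except $\tau_0$, unless we say otherwise. We write $o(1)$ for a quantity that tends to zero uniformly as $\tau_0\to0$. Tensors carry the Euclidean norm, repeated spatial indices are summed, and $\jp z=(1+|z|^2)^{1/2}$.

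\subsection{Outline of the paper}
Section \ref{s:prelim} sets up the equations and treats the linearized Euler flow. Section \ref{s:energy} proves the energy estimate. Theorem \ref{t:main} and Corollary \ref{c:small} are proved in Section \ref{s:main}.

\section{Preliminaries}\label{s:prelim}

\subsection{The collision operator}
The operator $Q$ commutes with translations and dilations of the velocity: if $f(v)=\hat f(\frac{v-u}c)$ and $g(v)=\hat g(\frac{v-u}c)$, then $Q(f,g)(v)=Q(\hat f,\hat g)(\frac{v-u}c)$. Let $B(f,g)=Q(f,g)+Q(g,f)$. The \emph{collision invariants} are the linear combinations $\chi$ of $1,\xi,|\xi|^2$. They satisfy $\int\chi B(f,g)\dd\xi=0$ and $B(\mu,\mu\chi)=0$. Let $\Pi$ be the orthogonal projection onto them in $L^2(\mu\dd\xi)$, and let $h^\perp=h-\Pi h$.

Put $\Sigma=A[\mu]$ and $|z|_\Sigma^2=\Sigma z\cdot z$. We use two classical facts \cite{DL,Guo}:
\begin{gather}
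|z|_\Sigma^2\approx\jp\xi^{-3}\big(|z|^2+|\xi\times z|^2\big),\label{e:Sigma}\\
-\int h\,B(\mu,\mu h)\dd\xi\gtrsim\int\mu\big(\jp\xi^{-1}|h^\perp|^2+|\nabla h^\perp|_\Sigma^2\big)\dd\xi .\label{e:Guo}
\end{gather}

\begin{lemma}\label{l:coeff}
We have $A[|f|]\lesssim\|\jp\xi^7f\|_{L^2}\,\Sigma$ and $|b[f]|\lesssim\|\jp\xi^7f\|_{H^1}\jp\xi^{-2}$.
\end{lemma}

\begin{proof}
The kernel of $A[f]z\cdot z$ is $|(\xi-\xi_*)\times z|^2|\xi-\xi_*|^{-3}$. Where $|\xi-\xi_*|\ge1$, use $|\xi-\xi_*|^{-1}\lesssim\jp{\xi_*}/\jp\xi$ to bound it by $C\jp{\xi_*}^5|z|_\Sigma^2$. Where $|\xi-\xi_*|\le1$, use $\jp\xi\approx\jp{\xi_*}$ and $|\xi|^{-1}\in L^2_{\rm loc}$. The bound on $b[f]$ follows in the same way from $|\xi|^{-2}\in L^{6/5}_{\rm loc}$ and $H^1\subset L^6$.
\end{proof}

\subsection{Compactifying time}\label{s:conformal}
Write $f(t,x,v)=F(\tau,X,V)$ with $\tau=1/t$, $X=x/t$, $V=tv-x$. Then \eqref{e:Landau} becomes
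\begin{equation}\label{e:F}
\cT F=\tau^{-2}Q(F,F),\qquad\cT=-\partial_\tau+V\cdot\nabla_X,
\end{equation}
to be solved as $\tau$ decreases from $\tau_0$ to $0$. The local theory is standard (compare \cite{HSTlandau,HSTrough}), but we record the version that we need. Let $\|F\|_{m,l}=\sum_{|\alpha|\le m}\|\jp{(X,V)}^l\partial^\alpha F\|_{L^2(\R^6)}$.

\begin{lemma}\label{l:local}
Each $0\le F_0\in\mathcal S(\R^6)$ generates a unique maximal solution $F\ge0$ of \eqref{e:F} that is $C^1$ in $\tau$ with values in $\mathcal S$. It depends continuously on $F_0$ on compact time intervals. It extends past any $\tau_1>0$ up to which $\|F\|_{7,2}$ stays bounded.
\end{lemma}

\begin{proof}
For a given Schwartz function $H\ge0$, consider the linear equation $\cT F=\tau^{-2}Q(H,F)$. For $m\ge7$ and $l\ge2$, the growth rate of $\|F\|_{m,l}$ (in its Hilbert form) is at most
\begin{equation}\label{e:tame}
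C\tau^{-2}\big(\|H\|_{m-1,2}\|F\|_{m,l}+\|H\|_{m,2}\|F\|_{m-1,l}\big).
\end{equation}
To see this, note that $\|A[H]\|_{L^\infty_V}\lesssim\|\jp V^2H\|_{L^2_V}$, and consider $A[\partial^\gamma H]:D_V^2\partial^{\alpha-\gamma}F$ tested against $\jp{(X,V)}^{2l}\partial^\alpha F$. If $\gamma=0$, integrate by parts twice and use $A[H]\ge0$. If $|\gamma|=1$, one integration by parts gives the principal term $-\frac12A[\partial^\gamma H]:\partial^\gamma(\nabla_V\partial^{\alpha-\gamma}F)^{\otimes2}$, and we integrate by parts again. If $2\le|\gamma|\le m-3$, put the coefficient in $L^\infty$. If $|\gamma|\ge m-2$, put $D_V^2\partial^{\alpha-\gamma}F$ in $L^\infty_XL^2_V$. The product $HF$ and the transport of the weight obey \eqref{e:tame} as well.

The linear equation is therefore solvable by vanishing viscosity, and it preserves nonnegativity. By \eqref{e:tame}, the Picard iterates are bounded in $\|\cdot\|_{7,2}$ for a short time. They are then bounded in $\|\cdot\|_{7,l}$ and, by induction on $m$, in every $\|\cdot\|_{m,l}$, since these estimates are linear in the top norm. Differences contract in $\|\cdot\|_{0,2}$, because $\|Q(H,F)\|_{0,2}\lesssim\|H\|_{0,2}\|F\|_{7,2}$. The same estimates give uniqueness and continuation, and interpolation gives continuous dependence.
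\end{proof}

\subsection{Fluid variables}
We parametrize Maxwellians by $U=(n,u,S)\in(0,\infty)\times\R^3\times\R$:
\[
M=M_U=e^S\mu(\xi),\qquad\xi=\frac{V-u}c,\qquad c=\frac{e^{-S/5}n}{\sqrt{15}},\qquad\rho=\int M\dd V=e^Sc^3 .
\]
The derivative of $M_U$ in the direction $Y=(Y_n,Y_u,Y_S)$ is $M\chi[Y]$, where
\[
\chi[Y]=\frac{Y_n}n|\xi|^2+\frac{Y_u\cdot\xi}c+Y_S\Big(1-\frac{|\xi|^2}5\Big),\qquad
|Y|_U^2:=\int\mu\,\chi[Y]^2\dd\xi=\frac{e^{-2S/5}Y_n^2+|Y_u|^2}{c^2}+\frac25Y_S^2 .
\]
Let $\jp{\cdot,\cdot}_U$ be the corresponding inner product. Define matrices $\bA_i(U)$ by $\chi[\bA_iY]=\Pi(V_i\chi[Y])$. They are symmetric for $\jp{\cdot,\cdot}_U$, and they are the matrices of the Euler system:
\[
\bA_i\partial_iY=\Big(u\cdot\nabla Y_n+\tfrac13n\dv Y_u,\ \ u\cdot\nabla Y_u+\tfrac13e^{-2S/5}n\nabla Y_n,\ \ u\cdot\nabla Y_S\Big).
\]

Given a solution of \eqref{e:F} with positive mass density, write $F=M_U+G$, where $\int G\,(1,V,|V|^2)\dd V=0$. The conservation laws are
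\begin{equation}\label{e:U}
-\partial_\tau U+\bA_i(U)\partial_iU=\cG,\qquad\chi[\cG]=-\Pi\big(M^{-1}V\cdot\nabla_XG\big).
\end{equation}
Note that $\Pi(M^{-1}g)$ depends on $g$ only through $\int g\,(1,V,|V|^2)\dd V$. By \eqref{e:profile},
\[
U_*(\tau,X)=\big(\tau^{-a}\fn(y),\tau^{-a}\fu(y),0\big),\qquad y=X/\tau^\beta,
\]
solves \eqref{e:U} with $\cG=0$. The last condition in \eqref{e:repulsive} enters through the next computation, which is taken from the stability theory of implosions \cite{CGSS}.

\begin{lemma}\label{l:commutator}
Let $w\ge0$ and $Y$ be smooth, one of them compactly supported. With all norms taken at $U_*$,
\[
-\int\jp{\partial_i(\bA_j(U_*))\partial_jY,\partial_iY}\,w\dd X\le\int\frac{\fb(y)}\tau|\nabla Y|^2w\dd X+C_0\int\frac{|Y||\nabla Y|}{\tau\jp y}\Big(|\nabla w|+\frac w{\tau^\beta\jp y}\Big)\dd X .
\]
\end{lemma}

\begin{proof}
Writing $U_*=(n,u,0)$, the inner product equals
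\[
\partial_iu_j\jp{\partial_jY,\partial_iY}+\frac{\partial_in}{3c^2}\big(\dv Y_u\,\partial_iY_n+\nabla Y_n\cdot\partial_iY_u\big).
\]
We have $\dv Y_u\,\partial_iY_n-\nabla Y_n\cdot\partial_iY_u=\dv(Y_u\partial_iY_n)-\partial_i(Y_u\cdot\nabla Y_n)$. After an integration by parts, which produces the error term, the bracket becomes $2\nabla Y_n\cdot\partial_iY_u$. The expression is then at least $(\lambda_{\min}(\nabla u)-\frac13|\nabla n|)|\nabla Y|^2=-\tau^{-1}\fb\,|\nabla Y|^2$.
\end{proof}

\subsection{The linearized Euler flow}
Let $\fU=(\fn,\fu,0)$ and $s=-\log\tau$. For a perturbation $(\tau^{-a}Y_n,\tau^{-a}Y_u,Y_S)(s,y)$ of $U_*$, the linearized Euler operator is $\partial_s+\mathcal L$, where
\[
\mathcal LY=(\beta y_i+\bA_i(\fU))\partial_iY+a\,(Y_n,Y_u,0)+D\bA_i(\fU)[Y]\,\partial_i\fU .
\]
Let $\cH$ be the completion of $C_c^\infty$ for the norm
\[
\|Y\|_\cH^2=\int\big(|\nabla^{k_0}Y|_\fU^2+|Y|_\fU^2\big)\jp y^{-4}\dd y .
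\]

\begin{lemma}\label{l:linear}
If $k_0$ is large, $e^{-s\mathcal L}$ is a strongly continuous semigroup on $\cH$. For all but countably many $\lambda\in(0,\beta/2)$ there are $\eps>0$, a finite-rank projection $\cP$ commuting with the semigroup, and an inner product on $\mathcal V=\cP\cH$, such that
\[
\|e^{-s\mathcal L}(1-\cP)\|\lesssim e^{-(\lambda+\eps)s},\qquad-\mathcal L\mathbf p\cdot\mathbf p\ge(\eps-\lambda)|\mathbf p|^2\quad\text{for }\mathbf p\in\mathcal V .
\]
\end{lemma}

\begin{proof}
The system is symmetric hyperbolic with linearly growing coefficients, so it preserves $C_c^\infty$. By \eqref{e:profile}, $\beta y\cdot\nabla\log\fc=-a+O(\jp y^{-1})$. Hence the transport of the factor $\fc^{-2}$ in the norm cancels the term $a(Y_n,Y_u,0)$ to leading order, and
\[
\frac{\dd}{\dd s}\int|Y|_\fU^2\jp y^{-4}\le\int\big(-\beta+C_0\jp y^{-1}\big)|Y|_\fU^2\jp y^{-4}.
\]
Next, differentiate $k_0$ times. The drift $\beta y$ contributes $-2k_0\beta|\nabla^{k_0}Y|_\fU^2$. We apply Lemma \ref{l:commutator} with $\tau=1$ to $\nabla^{k_0-1}Y$, and use $\fb\le\beta-\kappa$, to get
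\[
\frac{\dd}{\dd s}\int|\nabla^{k_0}Y|_\fU^2\jp y^{-4}\le(C_0-2k_0\kappa)\int|\nabla^{k_0}Y|_\fU^2\jp y^{-4}+C\sum_{q<k_0}\int|\nabla^qY|_\fU|\nabla^{k_0}Y|_\fU\jp y^{-5}.
\]
Take $2k_0\kappa\ge C_0+2$ and let $\|Y\|_w^2=\int|Y|_\fU^2\jp y^{-5}$. By interpolation, $\frac{\dd}{\dd s}\|Y\|_\cH^2\le-\beta\|Y\|_\cH^2+C\|Y\|_w^2$. Also $\frac{\dd}{\dd s}\|Y\|_w^2\le C\|Y\|_w^2$. So the flow extends to $\cH$, and
\[
\|e^{-s\mathcal L}Y\|_\cH\le e^{-\beta s/2}\|Y\|_\cH+Ce^{Cs}\|Y\|_w .
\]
The unit ball of $\cH$ is precompact for $\|\cdot\|_w$. By Hennion's theorem \cite{Hen}, such an inequality bounds the essential spectral radius of $e^{-\mathcal L}$ by $e^{-\beta/2}$. Choose $\lambda$ so that the circle of radius $e^{-\lambda}$ avoids the spectrum, and let $\cP$ be the Riesz projection for its exterior. The first bound is the spectral radius formula. On $\mathcal V$ the eigenvalues of $-\mathcal L$ have real part larger than $-\lambda$, which gives the second.
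\end{proof}

\section{The energy estimate}\label{s:energy}

\subsection{The reference state and the weights}
The constants $L\ge1$ and $k\ge\max\{9,k_0+4\}$ will be chosen in the proof of Proposition \ref{p:energy}. List the pairs $(m,m')$ of nonnegative integers with $m+m'\le k-1$ in increasing order of $m+m'$, breaking ties by increasing $m'$. Then append $(k,0)$. Call the entries $(m_j,m_j')$, $0\le j\le J$. We refer to $j$ as a \emph{level}, and to $|j|=m_j+m_j'$ as its \emph{order}. Set
\[
\delta=\frac1{10},\qquad\eta=\frac\delta{16J},\qquad0<\vartheta\le\eta,
\]
where $\vartheta$ is also smaller than a constant, depending on the profile, that appears in Lemma \ref{l:weights}.

Fix a smooth cutoff $0\le\zeta\le1$ that equals $1$ for $|X|\le1$ and $0$ for $|X|\ge2$. The reference state and its length scale are
\[
\bar U=\zeta U_*+(1-\zeta)\big(\sqrt{15}\,e^{-|X|^\vartheta/5},0,-|X|^\vartheta\big),\qquad
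\ell=\tau^\beta(L+\jp y)\big(\zeta+(1-\zeta)|X|^{-\vartheta}\big).
\]
For $|X|\ge2$ we have $M_{\bar U}=e^{-|X|^\vartheta}\mu(V)$ and $\ell\approx|X|^{1-\vartheta}$. Let $\varphi=e^{-\jp X^\vartheta}$ and $\omega=\tau^{-a}/\ell$. By \eqref{e:repulsive},
\begin{equation}\label{e:ref}
\begin{gathered}
\bar c\approx1+\ell^{1-r},\qquad|\bar u|\le C_0\bar c,\qquad e^{\bar S}\approx\varphi,\qquad\bar c/\ell\lesssim\omega\lesssim1/\tau,\\
\ell^{q+1}|\nabla^{q+1}\bar U|_{\bar U}\lesssim1,\qquad\ell^q|\partial_\tau\nabla^q\bar U|_{\bar U}\lesssim\bar c/\ell\qquad(q\ge0).
\end{gathered}
\end{equation}
The perturbation $Z=U-\bar U$ satisfies
\begin{equation}\label{e:Z}
-\partial_\tau Z+\bA_i(U)\partial_iZ+\big(\bA_i(U)-\bA_i(\bar U)\big)\partial_i\bar U=\cG-\mathrm{Res},
\end{equation}
where $\mathrm{Res}=0$ for $|X|\le1$ and $|\mathrm{Res}|_{\bar U}\lesssim1/\ell$ elsewhere. We write $z_q=\ell^q|\nabla^qZ|_{\bar U}$.

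The spatial weights are defined by
\[
\Gamma=\jp X+\tau^{-\delta}\varphi,\qquad e_j=\Gamma^{1-j/J}\ \ (j<J),\qquad e_J=1+\ell^{-2\eta},\qquad\dd\sigma_j=e_j\ell^{-3}\dd X .
\]
Note that $1/\Gamma=o(1)$. We will lose powers of $R=\Gamma^{\vartheta/\delta}$. Since $e_J\lesssim\Gamma^{1/(8J)}$, the gap between levels pays for them:
\begin{equation}\label{e:gap}
R^4e_j\lesssim\Gamma^{-1/(2J)}e_i\qquad\text{for }i<j .
\end{equation}
The barrier is built from
\[
N=e^\tau(1+|X|^2+|V|^2),\qquad\Lambda=\tau^{-\delta}+\exp(N^{\vartheta/2}),\qquad K_j=(J+1-j)K .
\]
At level $j$ we compare with the density
\[
\mathcal M_j=\frac M{W_j}+\Lambda^{-K_j}=\frac{e^S}{W_j}\,\fm_j,\qquad W_j=\frac{e_j\ell^{2m_j-3}c^{2m_j'}}\rho,\qquad\fm_j=\mu+p_j,\qquad p_j=\frac{W_j}{e^S}\Lambda^{-K_j}.
\]

The unknowns are $\tilde g_j=\nabla_X^{m_j}\nabla_V^{m_j'}G$ for $j<J$, and $\tilde g_J=\nabla_X^kG+M\chi[\nabla^kZ]$. At each $(\tau,X)$ we normalize them and regard them as functions of $\xi$:
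\[
G_j=e^{-S}\ell^{m_j}c^{m_j'}\nabla_X^{m_j}\nabla_V^{m_j'}G,\qquad g_j=G_j+\mu\chi_j,\qquad h_j=g_j/\fm_j,
\]
where $\chi_j=0$ for $j<J$ and $\chi_J=\ell^k\chi[\nabla^kZ]$. Each $G_j$ is orthogonal to the collision invariants in $L^2(\dd\xi)$. For functions of $\xi$ let
\[
\|g\|_j^2=\int\frac{|g|^2}{\fm_j}\dd\xi,\qquad\tn g_j^2=\int\frac{|g|^2+|\nabla g|_\Sigma^2}{\fm_j}\dd\xi .
\]
The dissipation at level $j$ is $\cD_j$, where
\begin{align*}
\cD_j^0&=\int\big(\jp\xi^{-1}\mu|h_j^\perp|^2+\Lambda^{-1}p_j|h_j|^2\big)\dd\xi+\tau^2\|g_j\|_j^2,\\
\cD_j&=\cD_j^0+\int\big(\mu|\nabla h_j^\perp|_\Sigma^2+p_j|\nabla h_j|_\Sigma^2\big)\dd\xi .
\end{align*}
Clearly $\cD_j^0\lesssim\|g_j\|_j^2$. With the collision frequency $\nu=\tau^{-2}e^S$, define
\[
E=\sum_{j=0}^J\int\|g_j\|_j^2\dd\sigma_j+\int z_0^2\dd\sigma_J,\qquad\bD=\sum_{j=0}^J\int\nu\cD_j\dd\sigma_j .
\]
The normalizations are chosen so that
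\begin{equation}\label{e:same}
\int\|g_j\|_j^2\dd\sigma_j=\iint\frac{|\tilde g_j|^2}{\mathcal M_j}\dd V\dd X .
\end{equation}

From now on the data are $F_0=M_{\bar U(\tau_0)+Z_0}$, with $Z_0$ smooth, small, and supported in $|X|\le1/2$. This is a positive Schwartz function. The next lemma is qualitative, and its constants may depend on $\tau_0$ and on the solution.

\begin{lemma}\label{l:finite}
On every compact time interval of existence, for all $m,m'$ and all large $|X|$,
\[
|\nabla_X^m\nabla_V^{m'}G|\lesssim\ell^{-m-1}\varphi\,e^{-|V|^2/3}+e^{-|(X,V)|/5},\qquad z_m\lesssim\ell^{-1}.
\]
The bounds are locally uniform when $Z_0$ ranges over a finite-dimensional space.
\end{lemma}

\begin{proof}
Let $X_0=X-(\tau_0-\tau)V$ and $\mathcal B=\exp(-\jp{X_0}^\vartheta-|V|^2/2)+\exp(-\jp{(X_0,V)})$, so that $\cT\mathcal B=0$. The functions $F$ and $A[F]$ are bounded, and so is $A[F]V\cdot V\le\int|V_*|^2|V-V_*|^{-1}F(V_*)\dd V_*$. Hence $Q(F,\mathcal B)\lesssim\mathcal B$, and the maximum principle gives
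\[
F\lesssim\mathcal B\lesssim\varphi\,e^{|V|-|V|^2/2}+e^{-|(X,V)|/2}.
\]
Interpolating on unit balls with the bounds on high derivatives, every derivative of $F$ is $O(\varphi^{0.9}e^{-0.4|V|^2}+e^{-0.4|(X,V)|})$. Every derivative of $Q(F,F)$ then obeys this bound with $\varphi^{1.8}$ in place of $\varphi^{0.9}$. Integrating along characteristics, $F-F_0(X_0,V)$ satisfies the estimate claimed for $G$.

So does $F_0(X_0,V)-F_0(X,V)$. For $|V|\le|X|/2$ this is the mean value theorem, and otherwise it follows from the decay in $V$. Since $F_0=M_{\bar U}$ for large $|X|$, taking moments gives $z_m\lesssim\ell^{-1}$. Finally, $G=(F-F_0)-(M_U-M_{\bar U})$.
\end{proof}

For large $|X|$ we have $e_j\ell^{-5}\lesssim|X|^{-4+5\vartheta}$, and everywhere $\mathcal M_j^{-1}\le\Lambda^{K_j}$. So, as long as $\rho>0$, the integrands in \eqref{e:same} have an integrable majorant, even after further differentiation of $G$ and multiplication by $\jp X^{1/2}$ and any power of $\jp V$. Therefore $E$ is finite, $E$ and $\sup_Xz_0$ are continuous in $(\tau,Z_0)$, the condition $\rho>0$ is open, and the integrations by parts below are legitimate.

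In the rest of this section we work on a time interval on which
\begin{equation}\label{e:boot}
E\le\tau_0^{\eta/2},\qquad\sup_Xz_0\le\tau_0^{\eta/8}.
\end{equation}
Then $c\approx\bar c$, $|u|\le C_0c$, $e^S\approx\varphi$, and $|\cdot|_U=(1+o(1))|\cdot|_{\bar U}$. Since $\chi_J=\Pi(g_J/\mu)$, we have $z_k\lesssim\|g_J\|_J$. The functions $\ell,\Gamma,\varphi$ and the norm $|\cdot|_{\bar U}$ vary by bounded factors on balls of radius $\ell/C$. The interpolation and Sobolev inequalities on such balls give
\begin{equation}\label{e:z}
\sum_{q\le k}\int z_q^2\dd\sigma_J\lesssim E,\qquad e_Jz_q^2\lesssim E\quad(q\le k-2).
\end{equation}

\subsection{The barrier}

\begin{lemma}\label{l:weights}
If $\vartheta$ is small and $K$ is large, the following hold.
\begin{enumerate}
\item[(a)] $p_j\lesssim\tau^4\jp\xi^{-30}$, and $p_i\lesssim\Lambda^{-1}p_j$ for $i<j$.
\item[(b)] $\jp\xi^3\mu\lesssim\Lambda^{-1}p_j$ whenever $|\xi|^2\ge CR$.
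\item[(c)] $Q(\mu,p_j)\le-C^{-1}\Lambda^{-1}p_j+C\tau^2\mu$, and $|\nabla_\xi\fm_j|_\Sigma\lesssim\fm_j$.
\item[(d)] At fixed $V$, $|\nabla_X\log\fm_j|\lesssim R/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $\tau,\ell,c,e^S,e_j,\jp\xi$ lies between $C^{-1}\Lambda^{-10}$ and $C\Lambda^{10}$. So for $K$ large depending on $k$,
\[
\Lambda^{-K_j-K/4}\lesssim p_j\lesssim\Lambda^{-K_j+K/4},
\]
which gives (a).

For (b), note that $\delta\log(1/\tau)\le\log\Gamma+\jp X^\vartheta$ and $c\lesssim\Gamma^{a/\delta}$. Thus
\[
\log\Lambda\lesssim\log(1/\tau)+\jp X^\vartheta+c^{2\vartheta}+\jp\xi^{2\vartheta}\lesssim R+\jp\xi,
\]
and (b) follows. Part (d) follows from (b), because $|\nabla_X\mu(\xi)|\lesssim\jp\xi^2\mu/\ell$ and $|\nabla_X\log p_j|\lesssim1/\ell$.

For (c), write $\Lambda^{-K_j}=e^{-\psi(|V|^2)}$ at fixed $(\tau,X)$, and let $\Theta=c^2N^{-1}(1+\vartheta K_jN^{\vartheta/2})$. Direct differentiation gives $\psi'>0$, $c^2(\psi'+|\psi''|/\psi')\le C_0\Theta$, and
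\[
\Sigma:D_\xi^2p_j=c^2\psi'p_j\Big(-2\tr\Sigma+4\big(\psi'-\psi''/\psi'\big)|V|_\Sigma^2\Big),\qquad|\nabla_\xi p_j|_\Sigma=2c\psi'|V|_\Sigma\,p_j .
\]
Since $V=c(\xi+u/c)$, \eqref{e:Sigma} gives $|V|_\Sigma^2\le C_0c^2\tr\Sigma$, and $\tr\Sigma\approx\jp\xi^{-1}$. Hence there is $\eps_0>0$, depending only on the profile, such that where $\Theta\le\eps_0$,
\[
\Sigma:D_\xi^2p_j\le-c^2\psi'p_j\tr\Sigma\le-C^{-1}\Lambda^{-1}p_j,\qquad|\nabla_\xi p_j|_\Sigma\lesssim p_j .
\]
Here we used $\Lambda\psi'\gtrsim N^{-1}\exp(N^{\vartheta/2})\gtrsim\jp\xi$.

Where $\Theta>\eps_0$, we have $|\xi|^2\le C_0(1+N/c^2)\le C_0(1+\vartheta K_j\log\Lambda)$. If $C_0\vartheta\le1/2$, this gives $1/\mu\lesssim\Lambda^{K_j/4}$, and so $p_j\lesssim\Lambda^{-K/2}\mu$. As $\Theta\lesssim\Lambda^{20}$, the quantities $p_j$, $|\nabla_\xi p_j|_\Sigma$ and $|\Sigma:D_\xi^2p_j|$ are all $O(\tau^2\mu)$ there. To finish, note that $8\pi\mu p_j\lesssim\tau^2\mu$ and $|\nabla\mu|_\Sigma\lesssim\mu$.
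\end{proof}

By (a), the norms $\|\cdot\|_j$ and $\tn\cdot_j$ get weaker as $j$ increases, up to constants. The dissipation at a given level does not control $\|g_j\|_j$, but it does control every later norm.

\begin{lemma}\label{l:compare}
At every $(\tau,X)$ the following hold.
\begin{enumerate}
\item[(a)] $\int\jp\xi^{-1}\mu|h_j-\chi_j|^2+\big(\int\jp\xi^3|G_j|\big)^2\lesssim\cD_j^0$, and $\int\jp\xi^3\mu|h_j-\chi_j|^2\lesssim R^2\cD_j^0$.
\item[(b)] $\int\fm_j|\nabla h_j^\perp|_\Sigma^2\lesssim\cD_j$, \ $\|G_j\|_j\lesssim\|g_j\|_j$, and $\tn{G_j}_j^2\lesssim\cD_j+\|g_j\|_j^2$.
\item[(c)] If $i<j$, then $\|G_i\|_j^2\lesssim R\,\cD_i^0$ and $\tn{G_i}_j^2\lesssim R\,\cD_i$.
\item[(d)] If $|i|+2<|j|$, then $e_j\|G_i\|_j^2\lesssim\Gamma^{-1/(2J)}E$ and $e_j\nu\tn{G_i}_j^2\lesssim\Gamma^{-1/(2J)}\bD$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G_j=\mu(h_j-\chi_j)+p_jh_j$, and $\int\jp\xi^3p_j|h_j|\lesssim\tau^2\|g_j\|_j$ by Lemma \ref{l:weights}(a). Since $G_j$ is orthogonal to the collision invariants, $h_j-\chi_j$ differs from $h_j^\perp$ by a collision invariant with coefficients $O(\tau^2\|g_j\|_j)$. This gives the first part of (a). The second follows by splitting at $|\xi|^2=CR$ and using Lemma \ref{l:weights}(b).

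Part (b) follows from $\nabla g_j=\fm_j\nabla h_j+h_j\nabla\fm_j$ and Lemma \ref{l:weights}(a),(c), because $\Pi h_j$ and $\chi_j$ have coefficients $O(\|g_j\|_j)$.

For (c), Lemma \ref{l:weights}(a),(b) give
\[
\fm_i^2/\fm_j\lesssim\mu+p_i^2/p_j\lesssim R\jp\xi^{-1}\mu+\Lambda^{-1}p_i,\qquad\fm_i^2/\fm_j\lesssim\fm_i .
\]
Now use $G_i=\fm_ih_i$, $\chi_i=0$ and $|\nabla G_i|_\Sigma\lesssim\fm_i(|\nabla h_i|_\Sigma+|h_i|)$.

For (d), fix $X$ and consider the ball of radius $\ell/(CR)$ around it. On this ball $\ell,c,e^S,\Gamma$ vary by bounded factors, and $u$ varies by $O(c)$. By Lemma \ref{l:weights}(d) and \eqref{e:Sigma}, the norms $\|\cdot\|_j$ at its points, viewed as norms on functions of $V$, are uniformly equivalent. The same holds for $\tn\cdot_j$. The Sobolev embedding $H^2\subset L^\infty$ for Hilbert-valued functions gives
\[
e_j\nu\tn{G_i}_j^2(X)\lesssim R^3\sum_{i'}\int_{\rm ball}\nu\tn{G_{i'}}_j^2\dd\sigma_j,
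\]
where $i'$ runs over the levels $(m_i+q,m_i')$, $q\le2$. All of these precede $j$, so (c) and \eqref{e:gap} give the second bound. The first is proved in the same way.
\end{proof}

\begin{lemma}\label{l:collision}
We have
\begin{equation}\label{e:coercive}
\int h_j\cdot B(\mu,g_j)\dd\xi\le-C^{-1}\cD_j+C\tau^2\|g_j\|_j^2 .
\end{equation}
Moreover, for any functions $f,g$ of $\xi$,
\begin{equation}\label{e:trilinear}
\Big|\int h_j^\perp Q(f,g)\dd\xi\Big|\lesssim\cN_j(f,g)\,\cD_j^{1/2},\qquad\cN_j(f,g):=\|f\|_J\tn g_j+\tn f_J\|g\|_j .
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $j$ and write $B(\mu,g)=B(\mu,\mu h)+Q(\mu,ph)+Q(ph,\mu)$. The first term is handled by \eqref{e:Guo}. For the second, integration by parts gives
\[
\int h\,Q(\mu,ph)=-\int p|\nabla h|_\Sigma^2+\frac12\int h^2Q(\mu,p),
\]
and we apply Lemma \ref{l:weights}(c). For the third, Lemmas \ref{l:coeff} and \ref{l:weights}(a) give $|A[ph]|\lesssim\tau^2\|g\|$, and so
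\[
\Big|\int h\big(A[ph]:D^2\mu+8\pi ph\mu\big)\Big|\lesssim\tau^2\|g\|^2 .
\]
This proves \eqref{e:coercive}. For \eqref{e:trilinear}, Lemma \ref{l:coeff}, \eqref{e:Sigma} and $\fm_J\lesssim\jp\xi^{-30}$ give
\[
\big|(A[f]\nabla g-b[f]g)\cdot\nabla h_j^\perp\big|\lesssim\big(\|f\|_J|\nabla g|_\Sigma+\tn f_J|g|\big)|\nabla h_j^\perp|_\Sigma .
\]
We conclude by the Cauchy--Schwarz inequality and Lemma \ref{l:compare}(b).
\end{proof}

\subsection{Propagating the energy}

\begin{proposition}\label{p:energy}
There are $L$ and $k$ such that, if $\tau_0$ is small and \eqref{e:boot} holds, then
\[
-\frac{\dd E}{\dd\tau}\lesssim\tau^{-1+\delta}+\tau^{-1-2\beta\eta}\int_{|X|\le1/2}z_0^2\,\jp y^{-4}\dd y .
\]
\end{proposition}

\begin{proof}
Call a function of $X$ \emph{negligible at level $j$} if its integral against $\dd\sigma_j$ is at most $o(1)\bD+C\tau^{-1+\delta}$. Put
\[
\mathbf z=1+\sum_{q\le k}z_q+\sum_i\|g_i\|_i,\qquad\mathbf g=\sum_i(\cD_i^0)^{1/2}.
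\]

\textbf{Step 1: two negligible quantities.}
Call $X$ \emph{dense} if $\varphi(X)\ge\tau^{2\delta}$, and \emph{dilute} otherwise. Let $\varpi=1/\tau$ at dense points and $\varpi=\tau^{-1+\delta}/\ell$ at dilute points. Then $c/\ell\lesssim\omega\lesssim\varpi$ and $|\partial_\tau\log\Gamma|\lesssim\varpi$. We claim that if $i\le j$ and $\int w^2\dd\sigma_j\lesssim1$, then
\begin{equation}\label{e:negligible}
\varpi R^2w\,(\cD_i^0)^{1/2}\quad\text{and}\quad\frac c\ell\,\mathbf z\,(\cD_j^0)^{1/2}\quad\text{are negligible at level }j .
\end{equation}
At dense points, $\nu\gtrsim\tau^{-2+2\delta}$ and $R^4+e_j\lesssim\tau^{-\delta}$. The two quantities are therefore at most
\[
\tau^\delta\nu\cD_i+C\tau^{-4\delta}w^2\qquad\text{and}\qquad\tau^\delta\nu\cD_j+C\tau^{-3\delta}(\tau^\beta/\ell)^2\mathbf z^2 .
\]
These are negligible, since $e_j\lesssim e_i$, $\int\tau^{2\beta}\ell^{-5}\dd X\lesssim1$, and $\int(\mathbf z-1)^2\ell^{-3}\dd X\lesssim1$. At dilute points $|X|$ is large, $c\approx1$, $R^2\lesssim\ell$, and $e_j\lesssim|X|\lesssim\ell^2$. There the two quantities are at most $C\tau^{-1+\delta}(w^2+\|g_i\|_i^2)$ and $C(\|g_j\|_j^2+\ell^{-2}\mathbf z^2)$, and $e_j\ell^{-5}$ is integrable. This proves \eqref{e:negligible}.

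\textbf{Step 2: the energy identity.}
We have $\cT G=\tau^{-2}Q(F,F)-\cT M$. The operator $\cT$ commutes with $\nabla_X$, and $[\nabla_V,\cT]=\nabla_X$. By \eqref{e:same},
\[
-\frac{\dd}{\dd\tau}\int\|g_j\|_j^2\dd\sigma_j=\iint\cT\Big(\frac{|\tilde g_j|^2}{\mathcal M_j}\Big)\dd V\dd X=\int\big(2\nu I_1+I_2+I_3+2I_4+I_5\big)\dd\sigma_j,
\]
where
\begin{gather*}
I_1=\int h_j\cdot e^{-2S}\ell^{m_j}c^{m_j'}\nabla_X^{m_j}\nabla_V^{m_j'}Q(F,F)\dd\xi,\qquad I_2=K_j\int p_j|h_j|^2\,\cT\log\Lambda\dd\xi,\\
I_3=\int\mu|h_j|^2\,\cT\log(W_j/M)\dd\xi,\qquad I_4=\int\mu\,h_j\cdot\fq_j\dd\xi,\\
\fq_j=-\frac{\ell^{m_j}c^{m_j'}}M\nabla_X^{m_j}\nabla_V^{m_j'}\cT M\quad(j<J),\qquad\fq_J=\frac{\ell^k}M\Big(\cT\big(M\chi[\nabla^kZ]\big)-\nabla_X^k\cT M\Big).
\end{gather*}
The term $I_5$ comes from $[\nabla_V,\cT]$ and is present only if $m_j'\ge1$. It is at most $C(c/\ell)\|g_j\|_j\|G_{j-1}\|_j$, since level $j-1$ is then $(m_j+1,m_j'-1)$. It is negligible by Lemma \ref{l:compare}(c) and \eqref{e:negligible}.

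\textbf{Step 3: collisions.}
We have $Q(F,F)=B(M,G)+Q(G,G)$ and $B(\mu,G_j)=B(\mu,g_j)$. By the Leibniz rule, $I_1$ is the left side of \eqref{e:coercive} plus $h_j$ tested against a remainder. The remainder is orthogonal to the collision invariants, so we may replace $h_j$ by $h_j^\perp$ and use \eqref{e:trilinear}. We claim that each of its terms $Q(f,g)$ satisfies
\begin{equation}\label{e:small}
\int\nu\,\cN_j(f,g)^2\dd\sigma_j\le o(1)\bD .
\end{equation}

Suppose first that one argument is a normalized derivative of $M$, and the other is $G_i$ with $|i|<|j|$. The derivative of $M$ is $\mu$ times a polynomial. If it has at most $k-2$ derivatives in $X$, the coefficients are bounded, by \eqref{e:ref} and \eqref{e:z}. Then $\cN_j^2\lesssim\tn{G_i}_j^2\lesssim R\cD_i$, and \eqref{e:gap} applies. Otherwise $|j|\ge k-1$ and $|i|\le1$, and there is an additional contribution $(z_{k-1}^2+z_k^2)\tn{G_i}_j^2$. It is handled by Lemma \ref{l:compare}(d) and \eqref{e:z}.

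The other terms are $Q(G_i,G_{i'})$, with $i,i'\le j$ and $|i|+|i'|=|j|$. If $|i|\le k-3$, Lemma \ref{l:compare}(b) gives
\[
\cN_j^2\lesssim\|G_i\|_J^2\,\cD_{i'}+\tn{G_i}_J^2\,\|g_{i'}\|_{i'}^2,
\]
and Lemma \ref{l:compare}(d) gives $\|G_i\|_J^2=o(1)$ and $\nu\tn{G_i}_J^2\le o(1)\bD$ uniformly in $X$. If $|i|\ge k-2$, then $|i'|+2\le4<|j|$. We then use
\[
\cN_j^2\lesssim\|G_{i'}\|_j^2\,\cD_i+\tn{G_{i'}}_j^2\,\|g_i\|_i^2
\]
in the same way. This proves \eqref{e:small}. Since $\nu\tau^2\lesssim1$, we conclude that $2\nu I_1+C^{-1}\nu\cD_j$ is negligible.

\textbf{Step 4: transport of the barrier.}
Since $\cT N=-N+2e^\tau X\cdot V\le0$, we have $\cT\log\Lambda\le\delta\tau^{-1-\delta}\Lambda^{-1}$. Where $\Lambda\ge\tau^{-2\delta}$, this is at most $\tau^{-1+\delta}$. Elsewhere $\varphi\ge1/\Lambda\ge\tau^{2\delta}$, so $X$ is dense and $\tau^{-1-\delta}=o(1)\nu$. Hence $I_2\le C\tau^{-1+\delta}\|g_j\|_j^2+o(1)\nu\cD_j$, which is negligible.

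\textbf{Step 5: reduction to the fluid part.}
The term $\cG$ in \eqref{e:U} is the integral of $V\cdot\nabla_XG$ against collision invariants that depend smoothly on $U$. When we differentiate it at most $k$ times, no product contains two factors of order above $k-3$. So by \eqref{e:ref}, \eqref{e:z} and Lemma \ref{l:compare}(a),(d),
\begin{equation}\label{e:G}
\ell^q|\nabla^q\cG|_U\lesssim\frac c\ell\,\Gamma^{-1/(4J)}\quad(q\le k-4),\qquad\ell^q|\nabla^q\cG|_U\lesssim\frac c\ell\big(\mathbf g+o(1)(z_{k-1}+z_k)\big)\quad(q\le k-1).
\end{equation}
The second bound also holds for $q=k$ if we omit the term in which all derivatives fall on $G$. By \eqref{e:U}, it follows that $|\partial_\tau U|_U+c|\nabla U|_U\le C_1c/\ell$, and that $\ell^q|\partial_\tau\nabla^qU|_U\lesssim(c/\ell)\mathbf z$ for $q\le k-1$.

Since $\cT M=M\chi[\cT U]$, each $\fq_j$ is a polynomial in $\xi$ with coefficients $O((c/\ell)\mathbf z)$. For $j=J$ this uses the cancellation of the two terms $\chi[\cT\nabla^kU]$. Also $|\cT\log(W_j/M)|\lesssim\varpi\jp\xi^3$. By Lemma \ref{l:compare}(a), replacing $h_j$ by $\chi_j$ changes $I_3$ by $O(\varpi R^2\|g_j\|_j(\cD_j^0)^{1/2})$ and $I_4$ by $O((c/\ell)\mathbf z(\cD_j^0)^{1/2})$. Both errors are negligible by \eqref{e:negligible}. Nothing is left for $j<J$, and for $j=J$ there remains
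\[
I=\int\mu|\chi_J|^2\,\cT\log(W_J/M)\dd\xi+2\int\mu\,\chi_J\cdot\Pi\fq_J\dd\xi .
\]
As $W_J$ does not involve $\Gamma$, we have $|I|\lesssim\omega\,\mathbf z\,z_k$. On $|X|\ge1/2$ this is at most $C\tau^{-a}(z_k^2+\ell^{-2}\mathbf z^2)$, which is negligible. It remains to estimate $\zeta(2X)I$.

\textbf{Step 6: damping of the top derivative.}
Let $|X|\le1$. There $\bar U=U_*$, $\ell=\tau^\beta(L+\jp y)$, and $\omega=\tau^{-1}(L+\jp y)^{-1}$. We have $\partial_\tau\ell\ge\beta L\tau^{-a}$, $|\nabla\ell|\le1$, and $|V|\le C_0\tau^{-a}\jp\xi$. Separating the factor $\ell^{2k}$ from $W_J$, we get
\begin{equation}\label{e:I3}
\int\mu|\chi_J|^2\,\cT\log(W_J/M)\dd\xi\le\big(2k(C_0-\beta L)+C_1\big)\omega z_k^2 .
\end{equation}

Next we compute $\Pi\fq_J$. By the conservation laws, $\nabla_X^k\cT M+V\cdot\nabla_X\nabla_X^kG$ is orthogonal to the collision invariants. Hence
\[
\Pi\fq_J=\ell^k\chi\big[(-\partial_\tau+\bA_i(U)\partial_i)\nabla^kZ\big]+\ell^k\Pi\big(M^{-1}V\cdot\nabla_X\nabla_X^kG\big),
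\]
up to an error of norm at most $C_1\omega z_k$, which arises when $\cT$ falls on the coefficients of $M\chi[\cdot]$. We now apply $\nabla^k$ to \eqref{e:Z} and sort the terms.
\begin{itemize}
\item The part of $\chi[\nabla^k\cG]$ in which all derivatives fall on $G$ cancels the last term above. The rest is bounded by \eqref{e:G}.
\item There are $k$ terms in which exactly one derivative falls on $\bA_i(U)$ and the others fall on $\partial_iZ$. In these we may replace $U$ by $U_*$, with error $o(1)\omega z_k$.
\item The only other term containing $\nabla^kZ$ is $D\bA_i(U)[\nabla^kZ]\partial_iU$. It contributes at most $C_1\omega z_k$.
\item The remaining terms contribute $O(\omega\sum_{q<k}z_q)$, by \eqref{e:ref} and \eqref{e:z}.
\end{itemize}
Since the tensor $\nabla^kZ$ is symmetric, we obtain, with $Z'=\nabla^{k-1}Z$,
\[
2\int\mu\,\chi_J\cdot\Pi\fq_J\le-2k\ell^{2k}\jp{\partial_i(\bA_j(U_*))\partial_jZ',\partial_iZ'}_{U_*}+C_1\omega z_k^2+C\omega z_k\Big(\sum_{q<k}z_q+\mathbf g\Big).
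\]
The term containing $\mathbf g$ is negligible by \eqref{e:negligible}. We apply Lemma \ref{l:commutator} with $w=\zeta(2X)\ell^{2k-3}e_J$. Its error term is $O(\int\omega z_{k-1}z_k\dd\sigma_J)$. By \eqref{e:repulsive},
\[
\fb/\tau=\omega(L+\jp y)\fb\le\omega\big((\beta-\kappa)L+C_0\big).
\]
Together with \eqref{e:I3}, the total coefficient of $\zeta(2X)\omega z_k^2$ is at most $2k(C_0-\kappa L)+C_1$. We choose $L$ with $\kappa L\ge C_0+1$, and then $k\ge C_1$. Since $\omega\lesssim\tau^{-a}$ for $|X|\ge1/2$, we get
\[
\int I\dd\sigma_J\le-\int\omega z_k^2\dd\sigma_J+C\sum_{q<k}\int\omega z_q^2\dd\sigma_J+o(1)\bD+C\tau^{-1+\delta}.
\]

\textbf{Step 7: conclusion.}
By \eqref{e:Z} and Lemma \ref{l:compare}(a), $|\partial_\tau Z|_{\bar U}\lesssim\omega(z_0+z_1+\mathbf g)+|\mathrm{Res}|_{\bar U}$. With \eqref{e:ref} and \eqref{e:negligible}, this gives
\[
-\frac{\dd}{\dd\tau}\int z_0^2\dd\sigma_J\le C\int\omega(z_0^2+z_1^2)\dd\sigma_J+o(1)\bD+C\tau^{-1+\delta}.
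\]
We add this to the estimates at all levels. For small $\tau_0$, the terms $o(1)\bD$ are absorbed by the dissipation from Step 3. Interpolation on balls of radius $\ell/C$ gives
\[
\sum_{q<k}\int\omega z_q^2\dd\sigma_J\le\eps\int\omega z_k^2\dd\sigma_J+C_\eps\int\omega z_0^2\dd\sigma_J
\]
for any $\eps>0$. Hence $-\dd E/\dd\tau\lesssim\tau^{-1+\delta}+\int\omega z_0^2\dd\sigma_J$. The region $|X|\ge1/2$ contributes $O(\tau^{-a})$ to the last integral. On $|X|\le1/2$ we have $\omega\dd\sigma_J\lesssim\tau^{-1-2\beta\eta}\jp y^{-4}\dd y$.
\end{proof}

\section{Proof of the main result}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $\lambda\in(\frac32\beta\eta,2\beta\eta)$ as in Lemma \ref{l:linear}, and decrease $\eps$ so that $\lambda+\eps<2\beta\eta$.

\textbf{Step 1: a family of data.}
Let $s=-\log\tau$, $s_0=-\log\tau_0$, and
\[
Y(s,y)=\zeta(2X)\,(\tau^aZ_n,\tau^aZ_u,Z_S)(\tau,X),\qquad X=\tau^\beta y,
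\]
so that $|Y|_\fU=\zeta(2X)z_0$. Since $C_c^\infty$ is dense in $\cH$, there is a linear map $\mathcal I:\mathcal V\to C_c^\infty$ with $\cP\mathcal I=\mathrm{id}$. For $\mathbf p\in\mathcal V$ with $|\mathbf p|\le\tau_0^\lambda$, let $Z_0$ be the perturbation supported in $|X|\lesssim\tau_0^\beta$ for which $Y(s_0)=\mathcal I\mathbf p$. Initially $G=0$, so
\[
E(\tau_0)\lesssim\tau_0^{2\lambda-2\beta\eta}\le\tau_0^{\beta\eta},\qquad\sup_Xz_0(\tau_0)\lesssim\tau_0^\lambda .
\]
Let $\tau_*(\mathbf p)$ be the infimum of the times down to which the solution exists, satisfies \eqref{e:boot}, and has $|\cP Y|\le\tau^\lambda$.

\textbf{Step 2: improving the bootstrap bounds.}
On the support of $\zeta(2X)$ we have $\bar U=U_*$. By \eqref{e:Z}, $\partial_sY+\mathcal LY=\mathcal F$, where $\mathcal F$ has three parts. We bound each of them in $|\cdot|_\fU$, together with its first $k_0\le k-4$ derivatives in $y$.
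\begin{itemize}
\item The terms quadratic in $Z$ are $O(\jp y^{-1}\ell^{2\eta})=O(\tau^{2\beta\eta})$, by \eqref{e:z}.
\item The term coming from $\cG$ is $O(\Gamma^{-1/(4J)})=O(\tau^{4\eta})$, by \eqref{e:G}.
\item The commutator with $\zeta(2X)$ is $O(\tau)$.
\end{itemize}
Since $\jp y^{-4}$ is integrable, $\|\mathcal F\|_\cH\lesssim e^{-2\beta\eta s}$. By Duhamel's formula and Lemma \ref{l:linear},
\[
\|(1-\cP)Y(s)\|_\cH\lesssim e^{-(\lambda+\eps)(s-s_0)}e^{-\lambda s_0}+\int_{s_0}^se^{-(\lambda+\eps)(s-s')}e^{-2\beta\eta s'}\dd s'\lesssim e^{-\lambda s}.
\]
Thus $\|Y\|_\cH\lesssim\tau^\lambda$ on $(\tau_*,\tau_0]$. Proposition \ref{p:energy} gives
\[
-\frac{\dd E}{\dd\tau}\lesssim\tau^{-1+\delta}+\tau^{-1+2\lambda-2\beta\eta},\qquad\text{and so}\qquad E\lesssim\tau_0^{\beta\eta}.
\]
By \eqref{e:z}, $\sup_Xz_0\lesssim\tau_0^{\beta\eta/2}$. For small $\tau_0$, both bounds in \eqref{e:boot} therefore hold with a factor $2$ to spare.

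\textbf{Step 3: choosing the parameter.}
Suppose that $\tau_*(\mathbf p)>0$ for every $\mathbf p$. For $\tau>\tau_*$ we have $\mathcal M_j\le C(\tau_*)\jp{(X,V)}^{-4}$. As $k\ge9$, \eqref{e:same} and \eqref{e:z} show that $\|F\|_{7,2}$ stays bounded. By Lemmas \ref{l:local} and \ref{l:finite} and Step 2, the solution extends past $\tau_*$ and continues to satisfy \eqref{e:boot} for a while. Hence $|\cP Y|=\tau^\lambda$ at $\tau=\tau_*$. Whenever this equality holds,
\[
\frac{\dd}{\dd s}\big(e^{2\lambda s}|\cP Y|^2\big)\ge2\eps-Ce^{-(2\beta\eta-\lambda)s}>0 .
\]
So the exit is transversal. It follows that $\tau_*$ is continuous in $\mathbf p$, and that $\tau_*=\tau_0$ when $|\mathbf p|=\tau_0^\lambda$. Then $\mathbf p\mapsto(\tau_0/\tau_*)^\lambda\,\cP Y|_{\tau=\tau_*}$ is a continuous retraction of a closed ball onto its boundary, which contradicts Brouwer's theorem. (If $\mathcal V=\{0\}$, the equality $|\cP Y|=\tau^\lambda$ is already impossible.) Hence $\tau_*(\mathbf p)=0$ for some $\mathbf p$. Let $f$ be the corresponding solution of \eqref{e:Landau} on $[t_0,\infty)$.

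\textbf{Step 4: asymptotics.}
By \eqref{e:z}, Lemma \ref{l:compare}(d) and the Sobolev inequality in $\xi$, for all $\tau\in(0,\tau_0]$,
\begin{equation}\label{e:final}
F=e^S\big(\mu(\xi)+O(\Gamma^{-1/(4J)})\big),\qquad|U-\bar U|_{\bar U}\le o(1)\min\{1,\ell^\eta\}.
\end{equation}
In particular, $f$ is bounded. We have $\rho_f(t,x)=t^{-3}\rho(1/t,x/t)$, and $\rho\approx\varphi\,(1+\ell^{1-r})^3$ by \eqref{e:ref}. This proves (a).

The point $x=t^ay$, $v=t^{-\beta}(y+w)$ corresponds to $X=\tau^\beta y$, $V=\tau^{-a}w$. For bounded $y$ we have $\ell\to0$ and $\Gamma\to\infty$, so \eqref{e:final} gives (b). Taking $w=-y$ in (b), we get for large $t$
\[
\int f(t,x,0)\dd x\ge t^{3a}\int_{|y|\le1}f(t,t^ay,0)\dd y\gtrsim t^{3a}=t^{3-3/r}.
\]

Finally, $\partial_\tau U$ and $\nabla U$ are bounded, uniformly in $\tau$, on compact subsets of $\{X\ne0\}$. So $U$ converges there as $\tau\to0$ to a limit $U^0$, whose density satisfies $\rho^0\approx|X|^{-3(r-1)}$ for $|X|\le1$. By \eqref{e:final},
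\[
f(t,x+tv,v)=F(\tau,v+\tau x,-x)\to f_\infty(x,v):=M_{U^0(v)}(-x)\qquad\text{for }v\ne0 .
\]
Since $\rho\lesssim\varphi\,(1+|X|^{-3(r-1)})$, dominated convergence shows that $f_\infty$ has the same mass as $f$. By Scheff\'e's lemma, the convergence holds in $L^1$. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:small}]
Let $f$ be given by Theorem \ref{t:main}. For $0<\theta\le1$, the function
\[
f^\theta(t,x,v)=\theta f(t_0+\theta t,x,v/\theta)
\]
solves \eqref{e:Landau} for $t\ge0$, because $Q$ commutes with dilations of $v$. At $t=0$ it is positive, its weighted $L^\infty$ norms in the statement are $O(\theta)$, and its $H^s$ norm is $O(\theta^{5/2-s})$. Its mass density is $\theta^4\rho_f(t_0+\theta t,x)$, and $\int f^\theta(t,x,0)\dd x=\theta\int f(t_0+\theta t,x,0)\dd x$. It remains to take $\theta$ small.
\end{proof}

\end{document}
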